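\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Cl}{{\rm Cl}}
\newcommand{\sys}{{\rm sys}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Df}{\mathfrak{D}}

\title{Equidistribution of CM points for unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a Shimura variety attached to a unitary group in $n\geq 3$ variables. Its CM points come in finite packets of isolated periodic points of modular correspondences. We prove that the individual packets are equidistributed as the discriminant tends to infinity, provided that the order is maximal, a fixed prime splits and there is no small subfield. For ball quotients, this gives the equidistribution of Galois orbits. Under the same conditions, we extend Duke's theorem to number fields of every degree. No subconvexity bound and no unproved hypothesis is used.
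\end{abstract}

\noindent
{\bf Classification AMS 2020:} 11G18, 14G35, 37A17, 37A44

\section{Introduction}

Let $k_0$ be a totally real number field and $k$ a totally imaginary quadratic extension of $k_0$. Let $(V,\langle\cdot,\cdot\rangle)$ be a non-degenerate Hermitian space over $k$, of dimension $n\geq3$ and of any signature. Write $G$ for its unitary group and $\A$ for the adeles of $k_0$. The quotient $\widehat X:=G(k_0)\backslash G(\A)$ carries an invariant probability measure $\widehat\lambda$. Choose a maximal compact subgroup $K_\infty$ of $G(k_0\otimes\R)$ and a compact open subgroup $K_f$ of $G(\A_f)$. Then $X:=\widehat X/K_\infty K_f$ is a finite union of Hermitian locally symmetric spaces, which may or may not be compact. Let $\lambda$ be the image of $\widehat\lambda$ in $X$.

Fix an $\OO_k$-lattice $\Lambda\subset V$ on which the form is integral. Fix also a prime $\p$ of $k_0$, with completion $\Q_p$, which splits in $k$ and at which $\Lambda$ is self-dual. The component of $G(\A)$ at $\p$ is then $\GL_n(\Q_p)$, and the stabilizer of $\Lambda$ there is $K_0:=\GL_n(\Z_p)$.

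Consider a totally real extension $F$ of $k_0$ of degree $n$, and a $k$-linear action of the CM field $E:=Fk$ on $V$ such that $\langle ev,v'\rangle=\langle v,\bar ev'\rangle$. The elements with $e\bar e=1$ form a maximal torus $T$ of $G$. Let $g\in G(\A)$ satisfy $g_\infty^{-1}T(k_0\otimes\R)g_\infty\subset K_\infty$. The image of $g$ in $X$ is {\it a CM point}, and we call $(F,g)$, together with the action, {\it a CM datum}. It is {\it maximal} if the lattice $g\Lambda$ is stable under $\OO_E$. The compact orbit $T(k_0)\backslash T(\A)g\subset\widehat X$ has a natural probability measure $\widehat\mu$. Its image in $X$ is the uniform measure on a finite set $P$, {\it the packet} of the datum.

Suppose that the datum is maximal, that $\p$ splits completely in $F$ and that $K_f$ has the factor $K_0$. Then the points of $P$ are isolated periodic points of the modular correspondence defined by ${\rm diag}(p,p^2,\ldots,p^n)$. Indeed, a conjugate of this matrix lies in $T(\Q_p)$, and one of its powers agrees, modulo the level, with an element of $T(k_0)$ having distinct eigenvalues. Dinh \cite{Dinh} showed that the isolated periodic points of a given order of an exterior modular correspondence are equidistributed when they are all taken together. Our theorem concerns one packet at a time. Let $D_F$ denote the absolute value of the discriminant of $F$.

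\begin{theorem}\label{th_main}
Let $(F_N,g_N)$ be maximal CM data with $D_{F_N}\to\infty$. Assume that
\begin{enumerate}
\item[\rm(i)] the prime $\p$ splits completely in every $F_N$;
\item[\rm(ii)] there is $c_0>0$ such that $D_{F'}\geq D_{F_N}^{c_0}$ for all $N$ and all fields $k_0\subsetneq F'\subset F_N$.
\end{enumerate}
Then the associated measures $\widehat\mu_N$ converge weakly to $\widehat\lambda$. In particular, the packets $P_N$ satisfy
$$\lim_{N\to\infty}{1\over|P_N|}\sum_{a\in P_N}\delta_a=\lambda.$$
\end{theorem}

Condition (ii) is automatic when $F_N/k_0$ has no intermediate field, e.g. when $n$ is prime or the Galois group is the symmetric group. Some condition on subfields is needed, since a fixed subfield can confine the packets to a proper special subvariety. Condition (i) is the classical splitting condition of Linnik \cite{Linnik}.

Assume now that $V$ has signature $(n-1,1)$ at one real place and is definite at the others, so that $X$ is a union of ball quotients. The reflex field of a CM point as above is $E$. On the canonical model \cite{Deligne}, the Galois group of $E$ acts on this point through the map $s\mapsto (s/\bar s)^{\pm1}$ from the finite ideles of $E$ to $T(\A_f)$. This map is onto by Hilbert's Theorem 90. Hence the packet is a Galois orbit.

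\begin{corollary}
Let $X$ be a ball quotient as above, of any dimension $n-1\geq2$. For CM points satisfying the hypotheses of Theorem \ref{th_main}, the Galois orbits over the reflex fields are equidistributed with respect to $\lambda$.
\end{corollary}

These statements are cases of the equidistribution conjecture for CM points, see Zhang \cite{Zhang}. It is known for modular curves by Duke \cite{Duke}, and there are results for Hilbert modular and quaternionic varieties and for products of modular curves \cite{KhayutinJoint,Venkatesh,Zhang}. All these come from forms of $\GL_2$. For groups of higher absolute rank, Clozel-Oh-Ullmo \cite{COU} cover points in a fixed Hecke orbit. We know of no earlier equidistribution theorem for packets with varying CM fields on these varieties.

The analogous problem for $\GL_n$ was solved for $n=3$ by Einsiedler-Lindenstrauss-Michel-Venkatesh \cite{ELMV}. Their method extends to prime $n$ under a subconvexity hypothesis, which Lemke Oliver-Thorner-Zaman \cite{LTZ} verified for almost all fields. For general $n$, entropy bounds were obtained in \cite{ELMVentropy,KhayutinTorus}. We also recall, without having been able to consult them, 2026 preprints of OpenAI on totally real fields of prime degree and primitive ones of degree four or six, with no splitting condition. In those cases our result for $\GL_n$ should not be regarded as new.

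As in \cite{ELMV}, we bound the mass of small sets by counting lattice vectors. There, one passes to a weak limit and needs positive entropy for almost every ergodic component. This requires estimates with bounded constants, which is where subconvexity enters. The divisor bound only gives estimates at scales $D_F^{-\epsilon}$, with a loss $D_F^{o(1)}$. Our main point is that, for $n\geq3$, such estimates are enough.

This is proved in Section \ref{section_crit}. The commutator argument used there is the high entropy method of Einsiedler-Katok \cite{EK}, which we carry out at a finite scale. The new step is Lemma \ref{lemma_all}, which prevents an orbit from alternating between long periods of high and of low entropy. Theorem \ref{th_main} is deduced in Section \ref{section_proof}, and Section \ref{section_gl} deals with $\GL_n$. See \cite{BLMV} for another finite-scale form of measure rigidity, and \cite{BKY} for sums over CM packets of the kind used below.

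\section{A criterion for asymptotic invariance}\label{section_crit}

Let $A$ be the diagonal subgroup of $\GL_n(\Q_p)$. Write $m_K$ for the Haar probability measure of a compact subgroup $K$, and $\|\cdot\|$ for the total variation norm. Suppose that $\GL_n(\Q_p)$ acts freely on the right on a standard Borel space with a probability measure $\mu$. For compact open subgroups $K'\subset K$, disintegrate $\mu$ along the orbits of $K$ and let $\mu(xK'|xK)$ be the conditional mass of $xK'$. Observe that
\begin{equation}\label{eq_tail}
\mu\{x:\ \mu(xK'|xK)<\eta\}\leq[K:K']\,\eta.
\end{equation}
{\it A cut} is a non-empty proper subset $I$ of $\{1,\ldots,n\}$. Define
$$K_{I,L}:=\{g\in K_0:\ g_{ij}\in p^L\Z_p\ \text{ for } i\in I,\ j\notin I\}.$$

\begin{proposition}\label{prop_crit}
Let $n\geq3$ and let $\mu_N$ be $A$-invariant probability measures on such spaces. Assume that there are $c>0$ and $\ell_N\to\infty$ such that, for every cut $I$ and every fixed $0<\epsilon<1$,
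\begin{equation}\label{eq_hyp}
\mu_N\{x:\ \mu_N(xK_{I,L}|xK_0)>p^{-cL}\}\to0,\qquad\text{where } L=\lfloor\epsilon\ell_N\rfloor.
\end{equation}
Then, for every open subgroup $J\subset K_0$ and every $g\in\GL_n(\Q_p)$,
$$\|\mu_N*m_J-\mu_N*m_{K_0}\|\to0\quad\text{and}\quad\|\mu_N*m_{K_0}*\delta_g-\mu_N*m_{K_0}\|\to0.$$
\end{proposition}

From now on the index $N$ is omitted. Let $e_{ij}$ be the matrix units and put $u_{ij}(\alpha):=1+\alpha e_{ij}$.

{\it An exponent} is an integer matrix $r$ with $r_{ii}=0$ and $r_{il}\leq r_{ij}+r_{jl}$ for all $i,j,l$. The matrices $g$ with $g_{ij}\in p^{r_{ij}}\Z_p$ form a ring, whose group of units is denoted by $K_r$. The entrywise maximum $r\vee s$ of two exponents is an exponent and $K_{r\vee s}=K_r\cap K_s$. If $r\leq s$ and $r_{ij}+r_{ji}>0$ for all $i\neq j$, then $[K_r:K_s]=p^{\sum(s_{ij}-r_{ij})}$. For $r\leq s$, define the conditional entropy
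$$H(s|r):=-\int\log\mu(xK_s|xK_r)\,d\mu(x).$$

We use three standard facts. The first is the chain rule, which holds for $H$ and for its integrand. Next, for $t\in\Z^n$ put $a_t:={\rm diag}(p^{t_i})$ and $(\partial t)_{ij}:=t_i-t_j$. As $\mu$ is $A$-invariant,
\begin{equation}\label{eq_shift}
\mu(xa_tK_s|xa_tK_r)=\mu(xK_{s+\partial t}|xK_{r+\partial t}),\qquad H(s+\partial t|r+\partial t)=H(s|r).
\end{equation}
Finally, let $r\leq s$ and $r\leq r'$. The orbits of $K_s$ form a finite partition of $xK_r$. Let $\pi(x)$ and $\pi'(x)$ be its conditional distributions given $xK_r$ and given $xK_{r'}$. Pinsker's inequality gives
\begin{equation}\label{eq_pinsker}
{1\over2}\int\|\pi-\pi'\|^2d\mu\leq H(s|r)-H(s\vee r'|r').
\end{equation}
In particular, the right-hand side is non-negative.

We first choose the scales. For $R\geq1$, let $c^j_R$ be the exponent whose $j$-th column vanishes and whose other off-diagonal entries equal $R$. For $i\neq j$, the function
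$$\phi_{ij}(R):=H(c^j_R+e_{ij}|c^j_R)\in[0,\log p]$$
is non-increasing by (\ref{eq_pinsker}). A diagonal argument gives integers $M\to\infty$ such that $M^{-3M}\ell\to\infty$ and such that the measure in (\ref{eq_hyp}) is at most $1/M$ for all cuts and all $\epsilon=M^{-q}$ with $1\leq q\leq3M$. Group these $3M$ values of $\lfloor\epsilon\ell\rfloor$ into $M$ triples of consecutive ones. By the pigeonhole principle, we can choose for each $N$ a triple $R<L<S$ so that
\begin{equation}\label{eq_scales}
R\to\infty,\qquad R/L\to0,\qquad L/S\to0,\qquad\phi_{ij}(R)-\phi_{ij}(S)\to0\quad\text{for all } i\neq j.
\end{equation}
The convergence in (\ref{eq_hyp}) holds for this $L$.

It is enough to prove the proposition along an arbitrary non-principal ultrafilter. All limits in this section are now taken along it. Put $h_{ij}:=\lim\phi_{ij}(R)$. A sequence of exponents $r$ is {\it moderate} if its entries are $O(L)$. Define
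$$\sigma_j(r):=\min\{r_{lq}+r_{qj}-r_{lj}:\ q\neq j,\ l\neq q\}.$$
This quantity does not change when $\partial t$ is added to $r$. If it is positive, $r+e_{ij}$ is an exponent. We say that $r$ is {\it wide at $j$} if $\sigma_j(r)-R\to+\infty$.

\begin{lemma}\label{lemma_step}
Let $r$ and $r+e_{ij}$ be moderate exponents. Then $\lim H(r+e_{ij}|r)\geq h_{ij}$. If $\sigma_j(r)\geq R$, then $H(r+e_{ij}|r)\leq\phi_{ij}(R)$, so the limit is $h_{ij}$.
\end{lemma}
\proof
Take $t_l:=-r_{lj}$. The $j$-th column of $r+\partial t$ vanishes and its other off-diagonal entries are the numbers $r_{lq}+r_{qj}-r_{lj}$. So $r+\partial t\leq c^j_S$, and $r+\partial t\geq c^j_R$ if $\sigma_j(r)\geq R$. It remains to apply (\ref{eq_shift}), (\ref{eq_pinsker}) and (\ref{eq_scales}).
\endproof

Let $(\mathcal X,\mathbb P)$ be the ultraproduct of our probability spaces, with its Loeb measure \cite{Loeb}. The limit of a uniformly bounded sequence of measurable functions is measurable on $\mathcal X$, and its integral is the limit of the integrals. Every measurable set is, up to a null set, an ultraproduct of measurable sets. Relations between sets or functions on $\mathcal X$ are understood almost everywhere.

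Let $B$ be the abelian group of sequences $t\in\Z^n$ with $t=O(L)$, modulo the ultrafilter. It contains $\Z^n$ and acts on $\mathcal X$ by $x\mapsto xa_t$, preserving $\mathbb P$. Let $B_{ij}$ be the subgroup where $t_i=t_j$, and $C_i$ the subgroup where only $t_i$ may be non-zero.

Suppose that $r$ is wide at $j$ and $r_{ij}=0$. For a fixed $w\geq1$, define a probability measure on $\Z/p^w\Z$ by
$$\nu_{ij}^w[r](x)(\alpha):=\mu(xu_{ij}(\alpha)K_{r+we_{ij}}|xK_r).$$
Let $r^{ij}$ be the exponent whose entry $(i,j)$ is $0$, whose other off-diagonal entries in the $j$-th column are $2L$, and whose remaining off-diagonal entries are $4L$. It is moderate and wide at $j$. The limits $\nu^w_{ij}:=\lim\nu_{ij}^w[r^{ij}]$ are compatible as $w$ varies. They define a probability measure $\nu_{ij}(x)$ on $\Z_p$ for $x\in\mathcal X$. By (\ref{eq_tail}), $0$ is in its support. Put
$$\Omega_{ij}:=\{x:\ \nu_{ij}(x)\neq\delta_0\},\qquad\Theta_{ij}:=\{x:\ \nu_{ij}(x)\text{ is the Haar measure}\}.$$

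\begin{lemma}\label{lemma_leaf}
{\rm(a)} If $r$ is moderate, wide at $j$ and $r_{ij}=0$, then $\lim\nu^w_{ij}[r]=\nu_{ij}^w$.

{\rm(b)} The set $\Omega_{ij}$ is invariant under $B_{ij}$ and under $\Z^n$.

{\rm(c)} If $\nu_{ij}(x)$ is invariant under a non-zero translation, then $x\in\Theta_{ij}$.
\end{lemma}
\proof
By Lemma \ref{lemma_step} and the chain rule, $H(s+we_{ij}|s)$ tends to $wh_{ij}$ for $s=r$ and for $s=r^{ij}$. Its limit is at least $wh_{ij}$ for $s=r\vee r^{ij}$. Two applications of (\ref{eq_pinsker}) give (a).

If $t\in B_{ij}$, then $a_t$ commutes with $u_{ij}$. Hence $\nu^w_{ij}[r^{ij}](xa_t)=\nu^w_{ij}[r^{ij}+\partial t](x)$, and (a) shows that $\nu_{ij}(xa_t)=\nu_{ij}(x)$.

Now let $t$ be the $i$-th basis vector of $\Z^n$ and put $r':=r^{ij}+e_{ij}-\partial t$. Then
$$\nu^w_{ij}[r'](xa_t)(\alpha)={\nu_{ij}^{w+1}[r^{ij}](x)(p\alpha)\over\nu^1_{ij}[r^{ij}](x)(0)}.$$
By (a), $\nu_{ij}(xa_t)$ is the restriction of $\nu_{ij}(x)$ to $p\Z_p$, rescaled and normalized. So $a_t$ maps each of the sets $\mathcal X\setminus\Omega_{ij}$ and $\Theta_{ij}$ into itself. As it preserves $\mathbb P$, both sets are invariant. This gives (b). In the situation of (c), $\nu_{ij}(x)$ is invariant under some $p^q\Z_p$. Then $xa_t^q\in\Theta_{ij}$, so $x\in\Theta_{ij}$.
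\endproof

\begin{lemma}\label{lemma_comm}
For distinct $i,j,l$, we have $\Omega_{ij}\cap\Omega_{jl}\subset\Theta_{il}$.
\end{lemma}
\proof
We may assume that $(i,j,l)=(1,2,3)$. Fix $w\geq1$ and put
$${\rm col}:=\sum_{q\neq3}e_{q3},\qquad{\rm row}:=\sum_{q\neq3}e_{3q},\qquad s_m:=c^3_{2R}-2Re_{12}+m\,{\rm row}.$$
For $m\geq0$, $s_m$ is an exponent whose entry $(1,2)$ vanishes. The exponent $s_0+m\,{\rm col}$ differs from $s_m$ by some $\partial t$.

The function $f(m):=H(s_m+w\,{\rm col}|s_m)$ is non-increasing. With $q:=\lfloor L/w\rfloor$, the chain rule and (\ref{eq_shift}) give
$$qf(L)\leq\sum_{m=0}^{q-1}f(mw)=H(s_0+qw\,{\rm col}|s_0)\leq2R\log p+H(c^3_{2R}+qw\,{\rm col}|c^3_{2R}).$$
To bound the last term, raise the entries of the third column by one unit in turn. All exponents met in this way have $\sigma_3\geq2R-1$. Lemma \ref{lemma_step} and $R/L\to0$ yield
$$\lim f(L)\leq w\sum_{m\neq3}h_{m3}.$$

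Put $s:=s_L$ and $e:=e_{13}+e_{23}$. We can pass from $s$ to $s+w\,{\rm col}$ through exponents, by unit steps, raising first the entry $(2,3)$, then $(1,3)$, then the others. The lower bound in Lemma \ref{lemma_step} applies to every step. Therefore
\begin{equation}\label{eq_two}
\lim H(s+we|s)=w(h_{13}+h_{23}).
\end{equation}

Define a probability measure on $(\Z/p^w\Z)^2$ by
$$\pi(x)(\gamma,\beta):=\mu(xu_{13}(\gamma)u_{23}(\beta)K_{s+we}|xK_s).$$
Define $\pi'$ in the same way with $s':=s+2Re_{12}$ in place of $s$. The exponent $s'$ is wide at $3$, so (\ref{eq_two}) also holds for $s'$. By (\ref{eq_pinsker}), $\lim\pi=\lim\pi'$. The marginals of $\pi'$ are $\nu^w_{13}[s']$ and $\nu_{23}^w[s']$, and their mean entropies tend to $wh_{13}$ and $wh_{23}$. So their mean mutual information tends to $0$. Pinsker's inequality and Lemma \ref{lemma_leaf}(a) give
\begin{equation}\label{eq_prod}
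\lim\pi=\nu_{13}^w\otimes\nu_{23}^w.
\end{equation}

Let $\Delta(x)$ be the distance from $\pi(x)$ to the product of its marginals. The elements of $K_{r^{12}+we_{12}}$ belong to $K_s$ and are diagonal modulo $p^w$. Replacing $x$ by its translate under such an element only multiplies the coordinates $\gamma$ and $\beta$ by units. So $\Delta$ is invariant under this group. By the definition of conditional measures,
$$\int\sum_\alpha\nu_{12}^w[r^{12}](x)(\alpha)\,\Delta(xu_{12}(\alpha))\,d\mu(x)=\int\Delta\,d\mu\to0.$$
On the other hand, $u_{12}(\alpha)\in K_{s+we}$, so the commutation relation gives
$$\pi(xu_{12}(\alpha))(\gamma,\beta)=\pi(x)(\gamma+\alpha\beta,\beta).$$
Thus, whenever $\nu^w_{12}(x)(\alpha)>0$, the product measure (\ref{eq_prod}) remains a product after this shear. This means that the translate of $\nu_{13}^w(x)$ by $\alpha\beta$ is the same for all $\beta$ charged by $\nu^w_{23}(x)$, among which is $0$.

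If $x\in\Omega_{12}\cap\Omega_{23}$, take non-zero $\alpha$ and $\beta$ in the supports of $\nu_{12}(x)$ and $\nu_{23}(x)$. As $w$ is arbitrary, $\nu_{13}(x)$ is invariant under translation by $\alpha\beta$. We conclude by Lemma \ref{lemma_leaf}(c).
\endproof

For a subgroup $B'\subset B$, let $\E_{B'}$ be the orthogonal projection of $L^2(\mathcal X)$ onto the $B'$-invariant functions. It is a conditional expectation and it commutes with $B$. So, if $f$ is invariant under $B''$ and $B'+B''=B$, then $\E_{B'}f=\E_Bf$. Put
$$f_{ij}:={\bf 1}_{\Omega_{ij}},\qquad\theta_{ij}:=\E_Bf_{ij}.$$
The next lemma is the only place where (\ref{eq_hyp}) is used.

\begin{lemma}\label{lemma_cut}
For every cut $I$, the set $Z$ where $\theta_{ij}=0$ for all $i\in I$, $j\notin I$ is null.
\end{lemma}
\proof
The set $Z$ is $B$-invariant and disjoint from these $\Omega_{ij}$. Represent it by measurable sets $Z_N$. Let $\rho$ be the exponent with all off-diagonal entries $2R$. Let $\rho'$ be obtained by adding $L$ to the entries $(i,j)$ with $i\in I$, $j\notin I$. Pass from $\rho$ to $\rho'$ by raising these entries by one unit in turn. There are $O(L)$ steps $(r,r+e_{ij})$, and in each of them $\sigma_j(r)\geq2R-1$.

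For each $N$, choose the step for which
$$-\int_{Z_N}\log\mu(xK_{r+e_{ij}}|xK_r)\,d\mu(x)$$
is largest. Along the ultrafilter, $(i,j)$ is constant. Let $t\in C_i$ have $t_i=r_{ij}$. By (\ref{eq_shift}) and Lemma \ref{lemma_leaf}(a), $\mu(xK_{r+e_{ij}}|xK_r)$ tends to $\nu^1_{ij}(xa_t)(0)$, which is $1$ on $Z$. The integrands are uniformly integrable by (\ref{eq_tail}), so the integral tends to $0$.

Sum over all steps and add $H(\rho|0)=O(R)$. Since $K_{\rho'}\subset K_{I,L}$, we get
$$-\int_{Z_N}\log\mu(xK_{I,L}|xK_0)\,d\mu(x)=o(L).$$
By (\ref{eq_hyp}), the left-hand side is at least $(\mathbb P(Z)-o(1))\,cL\log p$. Hence $\mathbb P(Z)=0$.
\endproof

\begin{lemma}\label{lemma_all}
We have $\Theta_{ij}=\mathcal X$ for all $i\neq j$.
\end{lemma}
\proof
Let $i,j,l$ be distinct. Lemma \ref{lemma_comm} gives $f_{jl}f_{ij}\leq f_{jl}f_{il}$. The group $C_i$ fixes $f_{jl}$, and $C_i+B_{ij}=C_i+B_{il}=B$. Applying $\E_{C_i}$, we obtain $f_{jl}\theta_{ij}\leq f_{jl}\theta_{il}$. Therefore
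\begin{equation}\label{eq_trans}
\theta_{ij}\leq\theta_{il}\quad\text{on the set }\{\theta_{jl}>0\}.
\end{equation}
At almost every point, the directed graph with edges $\{(i,j):\theta_{ij}>0\}$ is strongly connected by Lemma \ref{lemma_cut}, and transitive by (\ref{eq_trans}). So all $\theta_{ij}$ are positive. Exchanging $j$ and $l$ in (\ref{eq_trans}) now gives $\theta_{ij}=\theta_{il}$. The two sides of $f_{jl}f_{ij}\leq f_{jl}f_{il}$ thus have the same integral, and
$$f_{jl}f_{ij}=f_{jl}f_{il}.$$

Let $b\in C_j$ and denote translation by $b$ with a superscript. As $f_{il}^b=f_{il}$, the last identity and its translate give
$$f_{jl}f_{jl}^b\,(f_{ij}-f_{ij}^b)=0.$$
The second factor is $C_l$-invariant and the first one is $B_{jl}$-invariant. Applying $\E_{C_l}$, we see that $f_{ij}=f_{ij}^b$ on the $B$-invariant set $W_b:=\{\E_B(f_{jl}f_{jl}^b)>0\}$.

Fix an integer $q\geq2$. On $\{\theta_{jl}>1/q\}$, the conditional expectations of the indicator functions $f_{jl}^{mb}$, $0\leq m<q$, have sum larger than $1$. Two of them must overlap, so this set is covered by the $W_{mb}$ with $1\leq m<q$. It follows that $f_{ij}=f_{ij}^{q!\,b}$ on $\{\theta_{jl}>1/q\}$.

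By Euclidean division, every element of $C_j$ is the sum of some $q!\,b$ and an element of $\Z^n$. Lemma \ref{lemma_leaf}(b) shows that $f_{ij}$ is $C_j$-invariant on $\{\theta_{jl}>1/q\}$. Letting $q\to\infty$, we find that it is invariant under $C_j+B_{ij}=B$. So $f_{ij}=\theta_{ij}>0$, that is, $\Omega_{ij}=\mathcal X$. This holds for all pairs. Since $n\geq3$, Lemma \ref{lemma_comm} gives the result.
\endproof

\noindent
{\bf End of the proof of Proposition \ref{prop_crit}.}
Fix $w\geq 1$ and let $J_w\subset K_0$ be the principal congruence subgroup of level $p^w$. Put $r:=r^{ij}$. By Lemma \ref{lemma_all}, $\nu^w_{ij}[r]$ tends to the uniform measure, which means that
$$\|\mu*m_{K_{r+we_{ij}}}-\mu*m_{K_r}\|\to0.$$
The second measure is invariant under $u_{ij}(1)$. Convolve with $m_{J_w}$. As $K_{r+we_{ij}}J_w=(A\cap K_0)J_w$, the first measure becomes $\mu*m_{J_w}$. So $\mu*m_{J_w}$ is asymptotically invariant under all $u_{ij}(1)$. It is also invariant under $A\cap K_0$. These elements generate the finite group $K_0/J_w$, and the first assertion follows for $J_w$, hence for every $J$.

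For $a\in A$, choose $J$ such that $a^{-1}Ja\subset K_0$. Then $\mu*m_J*\delta_a=\mu*m_{a^{-1}Ja}$, and the first assertion gives the second one for $g=a$. The general case follows from $\GL_n(\Q_p)=K_0AK_0$.
\hfill$\square$

\section{Proof of the main result}\label{section_proof}

Put $D:=D_F$ and $d:=[k_0:\Q]$. Implied constants do not depend on $N$. For $y\in F$, let $|y|$ be the largest of its archimedean absolute values. Let $\Df$ be the different of $F$ over $\Q$.

The completion of $V$ at $\p$ is $\Q_p^n\oplus\Q_p^n$, that of $\Lambda$ is $\Z_p^n\oplus\Z_p^n$, and $\langle v,v\rangle=\sum v_i'v_i''$ for $v=(v',v'')$. The group $\GL_n(\Q_p)$ acts on the two summands by the standard representation and its dual. By (i), the completion of $\OO_F$ at $\p$ is $\Z_p^n$, and it preserves $g\Lambda$. After multiplying $g$ on the right by an element of $K_0$, we may therefore assume that $g^{-1}T(\Q_p)g=A$. This does not affect the assertion, because $K_0$ is compact. Now $\widehat\mu$ is $A$-invariant.

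Let $y_1,\ldots,y_n\in\Q_p$ be the corresponding components of $y\in F$ above $\p$. For a cut $I$, put $Y_I(y):=\sum_{i\in I}y_i$.

\begin{lemma}\label{lemma_lattice}
There is $\kappa>0$ such that the following estimates hold for large $N$.

{\rm(a)} If $D^{-\kappa}\leq\varrho\leq1$, there are $O(\varrho^{(n-1)d}\sqrt D)$ points $y\in\Df^{-1}$ with $|y|\leq\varrho$.

{\rm(b)} If $C\geq1$ is fixed and $p^L\leq D^\kappa$, there are $O(p^{-L}\sqrt D)$ points $y\in\Df^{-1}$ with $|y|\leq C$ and with $Y_I(y)$ in a given class modulo $p^L$.
\end{lemma}
\proof
If $\xi\in\OO_F\setminus k_0$, the order $\OO_{k_0}[\xi]$ has discriminant $O(|\xi|^{dn^2})$. By (ii), there is $\kappa>0$ such that every $\xi\in\OO_F$ with $|\xi|\leq D^\kappa$ lies in $\OO_{k_0}$.

Let $\mathcal M\subset F$ be a lattice and $\mathcal M^*$ its dual for the trace form. Apply Poisson's formula to a non-negative Schwartz function which is at least $1$ on the unit ball and whose Fourier transform is supported in that ball. We find that a coset of $\mathcal M$ has at most
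$$O\big(\varrho^{nd}\,{\rm covol}(\mathcal M)^{-1}\,\#\{\zeta\in\mathcal M^*:\ |\zeta|\leq1/\varrho\}\big)$$
points with $|y|\leq\varrho$. For $\mathcal M=\Df^{-1}$, the covolume is $D^{-1/2}$ and $\mathcal M^*=\OO_F$. The relevant $\zeta$ lie in $\OO_{k_0}$, so their number is $O(\varrho^{-d})$. This proves (a).

For (b), let $\mathcal M$ be the sublattice of $\Df^{-1}$ where $Y_I\equiv0$ modulo $p^L$. Its index is $p^L$ and $\mathcal M^*=\OO_F+\Z p^{-L}\xi_I$. Here $\xi_I\in\OO_F$ is congruent, modulo $p^L$, to $1$ at the primes above $\p$ indexed by $I$ and to $0$ at all other primes above $p$. Let $\zeta\in\mathcal M^*$ satisfy $|\zeta|\leq1$. Then $p^L\zeta$ is congruent to $q\xi_I$ for some integer $q$, and it lies in $\OO_{k_0}$. So its $n$ components above $\p$ are equal. As $I$ is a cut, $p^L$ divides $q$ and $\zeta\in\OO_{k_0}$. There are $O(1)$ such $\zeta$, and (b) follows.
\endproof

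Let $x=G(k_0)z$ be a point of $\widehat X$. {\it The vectors of $x$} are the non-zero elements of $z^{-1}V\subset V\otimes\A$. A vector is {\it integral} if its finite part lies in the closure of $\Lambda$. Let $\|v\|$ be a fixed $K_\infty$-invariant Euclidean norm of the archimedean part. Together with $0$, the integral vectors of $x$ form a lattice whose covolume does not depend on $x$. So their smallest norm $\sys(x)$ is $O(1)$, by Minkowski's theorem.

The space $V$ is a line over $E$. It has a unique Hermitian form $\langle\cdot,\cdot\rangle_E$ whose trace to $k$ is the given form. If $z=tg$ with $t\in T(\A)$ and $v=z^{-1}v_0$, we call $y:=\langle v_0,v_0\rangle_E\in F^\times$ {\it the invariant} of $v$. It satisfies $\Tr_{F/k_0}(\xi y)=\langle\xi v_0,v_0\rangle$ for $\xi\in F$. Apply this identity to the elements of $\OO_F$ and, after completion, to the idempotents of $F$ at infinity and at $\p$. The former idempotents act by orthogonal projections after conjugation by $g$. We obtain, for an integral vector $v$,
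\begin{equation}\label{eq_inv}
y\in\Df^{-1},\qquad|y|=O(\|v\|^2),\qquad Y_I(y)=\sum_{i\in I}v_i'v_i''.
\end{equation}

\begin{lemma}\label{lemma_one}
Let $y\in F^\times$ with $|y|=O(1)$. The points of the orbit having an integral vector with invariant $y$ form a set of $\widehat\mu$-measure at most $D^{-1/2+o(1)}$, uniformly in $y$.
\end{lemma}
\proof
Let $U\subset T(\A)$ be the subgroup of elements which are units at all finite places, and put $\mathcal C:=T(k_0)\backslash T(\A)/U$. The image of $\mathcal C$ in the class group $\Cl(E)$ contains all classes $\mathfrak a/\bar{\mathfrak a}$. By Chevalley's formula \cite[Ch.~13, \S4]{Lang}, the number of classes fixed by conjugation is at most $2^\tau|\Cl(F)|$, where $\tau$ is the number of places ramified in $E/F$. Here $\tau=O(1)$, since $E=Fk$.

For number fields of bounded degree, the Brauer-Siegel theorem \cite{Brauer} says that the class number times the regulator is the discriminant to the power $1/2+o(1)$. The regulators of $E$ and $F$ have bounded ratio, and $D^2\leq D_E=O(D^2)$. Hence $|\mathcal C|\geq D^{1/2-o(1)}$.

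We may assume that some $v_0\in V$ has $\langle v_0,v_0\rangle_E=y$. All other solutions lie in $T(k_0)v_0$. So our set is the image of the set of $t\in T(\A)$ with $v_0\in tg\Lambda$. For such a $t$, write $\OO_Ev_0=\mathfrak b\cdot tg\Lambda$ with $\mathfrak b$ an integral ideal of $E$. This ideal determines $t$ modulo $U$. Comparing covolumes shows that its norm is $O(D)$. As $t\bar t=1$, the product $\mathfrak b\bar{\mathfrak b}$ does not depend on $t$. The divisor bound leaves $D^{o(1)}$ choices for $\mathfrak b$, and each of them accounts for a set of measure $1/|\mathcal C|$.
\endproof

Let $\varphi$ be a continuous probability density with compact support on the factor of $G(\A)$ away from $\p$. We assume that the finite parts of the elements of its support $\mathcal S$ preserve $\Lambda$. The measure $\mu:=\widehat\mu*\varphi$ is $A$-invariant, and $\GL_n(\Q_p)$ acts freely on $\widehat X$. For a compact open subgroup $K$ of $\GL_n(\Q_p)$, let $f_K$ be the density of $\mu*m_K$ with respect to $\widehat\lambda$.

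\begin{lemma}\label{lemma_hyp}
The measures $\mu$ satisfy {\rm(\ref{eq_hyp})} with $\ell=\kappa\log_pD$ and $c=1/5$.
\end{lemma}
\proof
Lemmas \ref{lemma_lattice}(a) and \ref{lemma_one}, together with (\ref{eq_inv}), bound the $\widehat\mu$-measure of $\{\sys<D^{-\eta}\}$ by $D^{-2\eta(n-1)d+o(1)}$ when $\eta>0$ is small. Translation by $\mathcal S$ changes $\sys$ by a bounded factor. So
\begin{equation}\label{eq_cusp}
\mu\{\sys<D^{-\eta}\}\to0\qquad\text{for every }\eta>0.
\end{equation}

Fix $\epsilon$ and $I$, and put $L:=\lfloor\epsilon\ell/2\rfloor$. Let $K\subset K_0$ be the group of matrices which are block diagonal modulo $p^L$ with respect to $I$ and its complement. It preserves $\sum_{i\in I}v_i'v_i''$ modulo $p^L$ on integral vectors.

Take any $x\in\widehat X$ and an integral vector $v$ of $x$ with $\|v\|=O(1)$. Every point of $x\mathcal S^{-1}K$ has an integral vector of norm $O(1)$ for which this sum is congruent to that of $v$. By (\ref{eq_inv}) and Lemmas \ref{lemma_lattice}(b) and \ref{lemma_one},
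$$\widehat\mu(x\mathcal S^{-1}K)\leq D^{o(1)}p^{-L}.$$

Unfolding the convolution gives $f_K(x)=O\big([K_0:K]\,\mathcal N(x)\,\widehat\mu(x\mathcal S^{-1}K)\big)$. Here $x=G(k_0)z$ and $\mathcal N(x)$ is the number of $\gamma\in G(k_0)$ with $z^{-1}\gamma z\in\mathcal S^{-1}\mathcal SK_0$. These elements act on the lattice of integral vectors of $x$ with bounded operator norm. They are determined by the images of vectors realizing the successive minima. Minkowski's second theorem then gives $\mathcal N(x)=O(\sys(x)^{-C})$ for a constant $C$.

Let $a\in A$ have diagonal entries $p^L$ on $I$ and $1$ elsewhere. Then $aKa^{-1}=K_{I,2L}$ and $f_{K_{I,2L}}(x)=f_K(xa)$. Therefore
$$\mu(xK_{I,2L}|xK_0)={f_K(xa)\over[K_0:K]f_{K_0}(x)}\leq{D^{o(1)}p^{-L}\over\sys(xa)^C\,f_{K_0}(x)}.$$
We have $\mu\{f_{K_0}<p^{-L/8}\}\leq p^{-L/8}$. By (\ref{eq_cusp}) and the $A$-invariance of $\mu$, we also have $\sys(xa)^C\geq p^{-L/8}$ outside a set of measure $o(1)$. Since $p^L$ is comparable to a fixed power of $D$, the last quotient is at most $p^{-L/2}$ outside a set of measure $o(1)$. As $\lfloor\epsilon\ell\rfloor$ is $2L$ or $2L+1$, the lemma follows.
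\endproof

Let $U_1$ be the unitary group in one variable for $k/k_0$. The determinant maps $\widehat X$ onto the compact group $Q:=U_1(k_0)\backslash U_1(\A)$.

\begin{lemma}\label{lemma_det}
The measures $\det_*\widehat\mu$ converge to the Haar measure of $Q$.
\end{lemma}
\proof
On $T$, the determinant is the norm $N_{E/k}$. Let $\psi$ be a non-trivial character of $Q$. Its integral vanishes unless $\psi\circ N_{E/k}$ is trivial on $T(\A)$. In that case, the Hecke character $s\mapsto\psi(s/\bar s)$ of $k$ is trivial on the norms from $E$. It is non-trivial by Hilbert's Theorem 90. By class field theory, it defines a fixed extension $k'\neq k$ of $k$ contained in $E$. The maximal totally real subfield of $k'$ is then a fixed field $F'$ with $k_0\subsetneq F'\subset F$. By (ii), this happens for only finitely many $N$.
\endproof

\noindent
{\bf End of the proof of Theorem \ref{th_main}.}
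By Lemma \ref{lemma_hyp} and Proposition \ref{prop_crit}, the unit vectors $f_{K_0}^{1/2}\in L^2(\widehat\lambda)$ are asymptotically invariant under $\GL_n(\Q_p)$. This is uniform on compact sets, since these vectors are $K_0$-invariant. The group $\SL_n(\Q_p)$ has Kazhdan's property (T) for $n\geq3$, so they are at distance $o(1)$ from $\SL_n(\Q_p)$-invariant vectors \cite[Ch.~1]{BHV}.

Let $G^1$ be the special unitary group. By strong approximation \cite[Th.~7.12]{PR}, $G^1(k_0)\SL_n(\Q_p)$ is dense in $G^1(\A)$. So the $\SL_n(\Q_p)$-invariant functions on $\widehat X$ are functions of the determinant. Using Proposition \ref{prop_crit} again, we see that for every open subgroup $J\subset K_0$, the density $f_J$ is at distance $o(1)$ in $L^1$ from a function of the determinant.

Let $\chi$ be a continuous function with compact support on $\widehat X$. Let $\bar\chi$ be its average along the fibers of the determinant, which is a continuous function on $Q$. Then
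$$\int\chi\,d(\widehat\mu*\varphi*m_J)=\int\bar\chi\circ\det\,d(\widehat\mu*\varphi*m_J)+o(1).$$
By Lemma \ref{lemma_det}, the right-hand side tends to $\int\chi\,d\widehat\lambda$. Finally, let the support of $\varphi$ and the group $J$ shrink to the identity. The uniform continuity of $\chi$ gives $\widehat\mu\to\widehat\lambda$.
\hfill$\square$

\begin{remark}\rm
Maximal data are plentiful. Suppose that $k/k_0$ is ramified at some finite prime and that $F/k_0$ is unramified at all such primes. Then the norms of ideals of $E$ fill the narrow class group of $F$. So there are an ideal $\mathfrak a$ of $E$ and an element $\alpha\in F^\times$, with prescribed signs, such that $\mathfrak a$ is self-dual for $\Tr_{E/k}(\alpha v\bar v')$. There are only finitely many self-dual lattices of given rank and signature, up to isometry.
\end{remark}

\begin{remark}\rm
We do not obtain the full conjecture for these varieties. The proof uses the split prime, the maximality of the order and condition (ii), and it gives no rate of convergence. On the other hand, Lemma \ref{lemma_hyp} tolerates a further factor $D^{o(1)}$. So any $A$-invariant probability measures bounded by $D^{o(1)}\widehat\mu$ also converge to $\widehat\lambda$, provided that their determinants are equidistributed.
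\end{remark}

\section{On the Einsiedler-Lindenstrauss-Michel-Venkatesh theorem}\label{section_gl}

We turn to $\GL_n$ over $\Q$. Here $\A$ denotes the adeles of $\Q$ and
$$\widehat X:=\GL_n(\Q)\R_{>0}\backslash\GL_n(\A),$$
with its invariant probability measure $\widehat\lambda$. Let $F\subset M_n(\Q)$ be a number field of degree $n$ and of any signature. Let $g\in\GL_n(\A)$ be such that the lattice $g\Z^n$ is stable under $\OO_F$ and $g_\infty^{-1}(F\otimes\R)g_\infty$ consists of normal matrices. The orbit $F^\times\R_{>0}\backslash\A_F^\times g$ is compact. Let $\widehat\mu$ be its invariant probability measure.

\begin{theorem}\label{th_gl}
Let $n\geq3$ and let $(F_N,g_N)$ be as above with $D_{F_N}\to\infty$. Assume that a fixed prime $p$ splits completely in every $F_N$ and that condition {\rm(ii)} holds with $k_0=\Q$. Then $\widehat\mu_N$ converges weakly to $\widehat\lambda$.
\end{theorem}

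In particular, for totally real fields, the compact orbits of the diagonal group in $\PGL_n(\Z)\backslash\PGL_n(\R)$ attached to the ideal classes of $F_N$ are together equidistributed. This is the analogue in degree $n$ of Duke's theorem on closed geodesics.

\proof
We follow Section \ref{section_proof}. Represent points of $\widehat X$, including $g$, by matrices $z$ whose determinant has adelic norm $1$. A vector of $x$ is now a pair
$$v=(v',v'')=(z^{-1}v_0',\,{}^tz\,v_0''),\qquad v_0',v_0''\in\Q^n\setminus\{0\}.$$
Let $\sys(x)$ be the smallest norm of an integral $v'$. By Minkowski's theorem, there is an integral pair with $\|v'\|=\sys(x)=O(1)$ and $\|v''\|=O(1)$.

On the orbit, define the invariant $y\in F^\times$ by $\Tr(\xi y)=(\xi v_0')\cdot v_0''$ for all $\xi\in F$. Then (\ref{eq_inv}) holds with $\|v'\|\|v''\|$ in place of $\|v\|^2$. Lemma \ref{lemma_lattice} and its proof are unchanged, except that covolumes are multiplied by bounded factors.

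We check Lemma \ref{lemma_one} for pairs whose two norms are $O(1)$, which are the only ones needed. The rational pairs with invariant $y$ form a single orbit of $F^\times$. Fix one of them, and consider the ideles $t$ of norm $1$ for which it gives an integral bounded pair at $z=tg$. The ideal $\mathfrak b$ defined by $\OO_Fv_0'=\mathfrak b\cdot tg\Z^n$ divides $y\Df$, whose norm is $O(D)$. So there are $D^{o(1)}$ choices for the finite part of $t$ modulo units.

Since $|N_{F/\Q}(y)|\geq1/D$ and $|y|=O(1)$, every archimedean absolute value of $y$ is at least a constant times $1/D$. At each archimedean place $\sigma$ of $F$, the norm of the component of $v'$ therefore lies between constant multiples of $1/D$ and $1$. This confines $\log|t_\sigma|$ to an interval of length $O(\log D)$. In these coordinates, the total volume of the orbit is comparable to the class number times the regulator, which is $D^{1/2+o(1)}$. The required bound $D^{-1/2+o(1)}$ follows.

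The proof of Lemma \ref{lemma_hyp} now applies, with $D^{-\eta(n-1)+o(1)}$ as the bound leading to (\ref{eq_cusp}). In Lemma \ref{lemma_det}, take $Q:=\Q^\times\R_{>0}\backslash\A^\times$. A non-trivial character of $Q$ which is trivial on the norms from $F$ defines a fixed abelian subfield of $F$, and (ii) excludes this for large $N$. The end of the proof is the same, with $G^1=\SL_n$.
\endproof

\end{document}
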